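# Deterministic Directed Minimum Cut in Almost-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fleischmann, Li, Saranurak and Wang recently gave a Monte Carlo reduction from minimum cut in a weighted digraph with $m$ arcs to maximum flows of total size $\tilde O(m)$. We give a deterministic reduction with the same bound. For polynomially bounded integer weights, this yields a deterministic $m^{1+o(1)}$-time algorithm, improving the $\tilde O(mn)$ bound of Hao and Orlin. The method also finds an exact minimum-weight vertex cut in almost-linear time in digraphs of subpolynomial maximum degree.

## 1. Introduction

The *global minimum cut* problem asks for a nonempty proper vertex set of a weighted digraph whose entering arcs have minimum total weight. In the *rooted* problem, the set must avoid a given root. Two rooted computations, on the graph and on its reversal, solve the global problem.

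### Previous results

Running times below are for polynomially bounded integer weights, and $\lambda$ is the minimum cut value.

| Reference | Time | Guarantee |
|---|---|---|
| Hao–Orlin [HO] | $\tilde O(mn)$ | exact, deterministic |
| Gabow [Gab] | $\tilde O(m\lambda)$, unweighted | exact, deterministic |
| Cen et al. [CLN+] | $m^{1+o(1)}\min\{\sqrt n,\,n/m^{1/3}\}$ | exact, randomized |
| Quanrud [Qua], Mosenzon [Mos] | $m^{1+o(1)}$ for fixed $\varepsilon$ | $(1+\varepsilon)$-approximate, randomized |
| Fleischmann et al. [FLSW] | $m^{1+o(1)}$ | exact, randomized |
| **This paper** | $m^{1+o(1)}$ | **exact, deterministic** |

For undirected graphs, the gap between randomized and deterministic algorithms was closed by a sequence of papers including [LP, Li, HLRW]. For weighted digraphs, the Hao–Orlin bound from 1994 has, to my knowledge, remained the best deterministic bound.

### New results

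The *cost* of an algorithm is the total size of its maximum-flow instances plus the number of elementary operations it performs outside them. The notation $\tilde O$ hides powers of $\log m$.

**Theorem 1.** *A global or rooted minimum cut of a digraph with nonnegative arc weights can be found deterministically at cost $\tilde O(m)$. The cost does not depend on the weights. For integer weights at most $W$, the flow instances have integer capacities at most $W\cdot\mathrm{poly}(m)$.*

This is the main theorem of [FLSW] with the randomness removed. Maximum flow with polynomially bounded integer capacities takes deterministic $m^{1+o(1)}$ time [BCK+], which gives the last row of the table. Our polylogarithmic factor is larger than that of [FLSW] and has not been optimized.

A *vertex cut* is a vertex set whose deletion leaves a digraph that is not strongly connected.

**Theorem 2.** *In a simple digraph with positive vertex weights and all in-degrees and out-degrees at most $\Delta$, a minimum-weight vertex cut (if one exists) can be found deterministically at cost $\tilde O(\Delta^2m)$.*

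For $\Delta=n^{o(1)}$ and polynomially bounded integer weights, this takes $m^{1+o(1)}$ time. The best previous bound I know for these digraphs is the randomized $mn^{11/12+o(1)}$ of Chuzhoy, Mosenzon and Trabelsi [CMT].

Both theorems follow from the next one. Write the vertex set as $V\cup\{r\}$, where $r\notin V$ is the root. Let $\partial(X)$ be the weight of the arcs entering $X$.

**Theorem 3 (source sets).** *Suppose $\partial(X)\ge1$ for every nonempty $X\subseteq V$. Given $d:V\to\mathbb R_{\ge0}$, one can find deterministically, at cost $\tilde O(m)$, a set $A\subseteq V$ such that*
$$|A|\le4\,d(V)\qquad\text{and}\qquad d(X)\le\beta\,\partial(X)\quad\text{for all }X\subseteq V\setminus A,$$
*where $\beta=O(\log^{13}m)$.*

### Approach and credit

We do not use arborescences. Quanrud's approximation algorithm [Qua] samples terminals and applies a divide-and-conquer procedure called *shrink-wrapping*; a related recursion appears in [CMT]. To keep subproblems small, it adds arcs from the root, and this loses exactness. Theorem 3 replaces both the sampling and the added arcs: the source set at one scale supplies the terminals, and the source set at the next scale is contracted into the root (Section 3).

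The main work is proving Theorem 3. In an acyclic graph, one can push the mass $d$ backwards along arcs and place a source wherever half a unit accumulates. In an undirected graph, one can repeatedly shrink the support of the mass using flows. Sections 4–6 show that every digraph has a *skeleton* that combines these two cases, and Section 7 uses it.

Section 4 builds on the strong components of Benczúr and Karger [BK] and on contraction in the style of Matula [Mat]. The ordered partitions in Section 6 are inspired by directed expander hierarchies [BBST, JLSW], although no expander decomposition is computed. The binary labels in Section 7 come from the isolating cuts method [LP].

## 2. Preliminaries

Delete loops, zero-weight arcs and arcs entering $r$. If some vertex is unreachable from $r$, the minimum cut is zero, so assume all are reachable. Put $n=|V|\le m$ and
$$\ell=\lceil\log_2m\rceil+2.$$
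Let $\operatorname{vol}(X)$ be the number of arcs with head in $X$, so that $|X|\le\operatorname{vol}(X)$ and $\operatorname{vol}(V)=m$. Arc weights are denoted by $w$.

For $X\subseteq U\subseteq V$, let $\partial_U(X)$ be the weight of the arcs from $U\setminus X$ to $X$. For an undirected graph $H$, let $\partial_H(X)$ be the weight of the edges with exactly one end in $X$. A set $X$ *splits* $P$ if both $P\cap X$ and $P\setminus X$ are nonempty.

We use max-flow min-cut in the following form. With supplies $s$ and demands $t$, the maximum flow value is
$$\min_X\ \big[s(X)+t(\overline X)+\text{capacity entering }X\big].\tag{1}$$

We also use two classical deterministic tools, each running in near-linear time.

**Flow decomposition by dynamic trees [ST].** A nonnegative arc weighting can be written as the sum of a nonnegative circulation and a nonnegative weighting with acyclic support. For a flow in a network of size $p$, one can list the endpoints and amounts of the $O(p)$ paths in a path-and-cycle decomposition.

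**Maximum adjacency orderings [NI, SW].** The vertices of a weighted undirected graph can be ordered $v_1,\dots,v_q$ so that each $v_i$ has the largest edge weight to $\{v_1,\dots,v_{i-1}\}$ among $v_i,\dots,v_q$. If that weight is $a_i$, then every cut separating $v_{i-1}$ from $v_i$ has weight at least $a_i$.

## 3. From source sets to exact cuts

In this section we assume Theorem 3.

**Lemma 4.** *Let $f$ be a submodular function on subsets of $V$ with $f\le\partial\le\Delta f$, for an integer $1\le\Delta\le m$. Suppose that, for any $T\subseteq U\subseteq V$ and $p>0$, a minimizer of $f(X)+p|T\setminus X|$ over $X\subseteq U$ can be found at cost $\tilde O(\operatorname{vol}(U))$. Then a minimizer of $f$ over nonempty sets can be found at cost $\tilde O(\Delta m)$.*

*Proof.* Let $\lambda$ be the minimum, and call the nonempty minimizers *optimal*. Let $\tau_0$ be the largest number such that $r$ reaches every vertex through arcs of weight at least $\tau_0$. Every nonempty subset of $V$ has an entering arc of weight at least $\tau_0$, and some nonempty subset has no heavier entering arc. Hence $\tau_0/\Delta\le\lambda\le m\tau_0$.

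We describe a *phase* that is given $\tau\le\lambda$, records some nonempty sets, and records an optimal set if $\lambda\le2\tau$. Start with $\tau=\tau_0/\Delta$. If the best recorded set has value at most $2\tau$, it is optimal. Otherwise $\lambda>2\tau$, and we double $\tau$. There are $O(\ell)$ phases. Within a phase, rescale so that $\tau=1$. Then Theorem 3 applies.

**Shrink-wrapping.** For $T\subseteq U$, the procedure $\mathrm{Search}(U,T)$ returns at once if $T=\emptyset$. Otherwise it does the following.

1. Find $X\subseteq U$ minimizing $f(X)+3|T\setminus X|$, and record $X$ if it is nonempty.
2. If $|T|>1$, divide $T\cap X$ into $T_1,T_2$ of size at most $\lceil|T|/2\rceil$. Call $\mathrm{Search}(X,T_1)$ and $\mathrm{Search}(X,T_2)$.

Suppose $\lambda\le2$ and an optimal set $S\subseteq U$ meets $T$. Submodularity and the choice of $X$ give
$$0\le f(S\cap X)\le f(S)+f(X)-f(S\cup X)\le\lambda-3\,|(T\cap S)\setminus X|.$$
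Thus $T\cap S\subseteq X$, and $S\cap X$ is an optimal set meeting $T\cap X$. If $|T|>1$, one of the two recursive calls inherits the hypothesis. If $|T|=1$, then $X\ne\emptyset$ and $f(X)\le f(S)$. So an optimal set is recorded.

**Choosing the calls.** Put $A_0=V$ and $A_\ell=\emptyset$. For $0<i<\ell$, obtain $A_i$ from Theorem 3 with $d(v)=\operatorname{vol}(\{v\})/2^i$. Taking $\beta\ge1$, we have for every $0\le i\le\ell$
$$|A_i|\le4m/2^i,\qquad \operatorname{vol}(X)\le\beta2^i\partial(X)\quad\text{for all }X\subseteq V\setminus A_i.$$
Run $\mathrm{Search}(V\setminus A_{i+1},\,A_i\setminus A_{i+1})$ for each $0\le i<\ell$. For an optimal set $S$, take the largest $i$ with $S\cap A_i\neq\emptyset$. In that run, $S$ lies in the first argument and meets the second, as required.

**Cost.** Consider any call in the $i$-th run. Comparing $X$ with $\emptyset$ gives $f(X)\le3|T|$, so
$$\operatorname{vol}(X)\le3\Delta\beta2^{i+1}|T|.$$
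At each recursion depth, the sets $T$ are disjoint subsets of $A_i$. The calls at the next depth therefore have total volume $O(\Delta\beta m)$. There are $O(\ell)$ depths. ∎

**Proof of Theorem 1.** Apply Lemma 4 with $f=\partial$ and $\Delta=1$. The required minimization is one minimum cut: contract everything outside $U$ into a source, drop the arcs entering it, and join each vertex of $T$ to a sink with capacity $p$. The claim about integer capacities is checked in Section 8. ∎

**Proof of Theorem 2.** Let $\omega$ denote the vertex weights. We may assume that the graph is strongly connected and not complete. Let $N(X)$ be the set of vertices outside $X$ that have an arc into $X$.

Fix a root $r$, and raise its weight to one more than the original total weight. Define $f(X)=\omega(N(X))$. This equals the coverage function $\omega(X\cup N(X))$ minus $\omega(X)$, so it is submodular. Give each arc $(u,v)$ weight $\omega(u)$. Then $f\le\partial\le\Delta f$.

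To minimize $f(X)+p|T\setminus X|$ over $X\subseteq U$, form a network on $U$, a source, a sink, and a new node $u'$ for each vertex $u$ with an arc into $U$. It has the following arcs:

- an arc of capacity $\omega(u)$ into $u'$, from $u$ if $u\in U$ and from the source otherwise;
- an infinite arc $(u',v)$ for each arc $(u,v)$ with $v\in U$;
- an arc of capacity $p$ from each vertex of $T$ to the sink.

The cheapest cut whose sink side meets $U$ in $X$ has value $f(X)+p|T\setminus X|$. So Lemma 4 applies.

If $X$ is nonempty and $r\notin X\cup N(X)$, then $N(X)$ is a vertex cut. Conversely, suppose a minimum vertex cut $S$ avoids $r$. Then, in the graph or its reversal, some nonempty $X$ avoiding $r$ has $N(X)\subseteq S$.

It remains to choose $r$. The graph is not complete, so $N(\{v\})$ is a vertex cut for some $v$. The set $\{v\}\cup N(\{v\})$ is heavier than $S$, so one of its at most $\Delta+1$ vertices lies outside $S$. Try each of them as the root, in both orientations, and keep the best answer. ∎

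For the rest of the paper, assume $\partial(X)\ge1$ for every nonempty $X\subseteq V$.

## 4. Two partitions of an undirected graph

A vertex set of an undirected graph is *$k$-strong* if every cut of its induced subgraph has weight at least $k$. Singletons are $k$-strong, and so is the union of two intersecting $k$-strong sets. The maximal $k$-strong sets, called *$k$-strong components*, therefore partition the vertices.

**Fact [BK].** If there are $p$ such components, the edges between them weigh at most $k(p-1)$.

To see this, repeatedly divide a piece along a cut of weight less than $k$ in its induced subgraph. No $k$-strong set is ever split, so the process ends with the components after $p-1$ divisions.

**Lemma 5.** *Given $k>0$ and an undirected graph $H$ on at most $n$ vertices, one can compute in near-linear time two vertex partitions $\mathcal B$ and $\mathcal C$. In each of them, every $k$-strong component lies within one part. Moreover:*

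*(a) Every part of $\mathcal B$ lies within a $(k/16)$-strong component.*

*(b) A set $X$ splits at most $4\ell\,\partial_H(X)/k$ parts of $\mathcal C$. If it splits any, then $\partial_H(X)\ge k/4$.*

*Proof.* We first give a routine, Refine, which partitions a graph so that

- (i) every $k$-strong set lies within one part, and
- (ii) no cut of weight less than $k/4$ splits a part.

Refine repeats the following step until no nodes remain. Compute a maximum adjacency ordering of the current $q$ nodes. Break it into intervals, starting a new interval at each $v_i$ with $a_i<k/4$, and contract each interval. Then output and delete, simultaneously, all contracted nodes of weighted degree less than $k$.

A node in the interval starting at $v_i$ has weight at most $a_i<k/4$ to earlier intervals. So the contracted graph has total weight less than $qk/4$, and fewer than $q/2$ nodes survive. Hence Refine runs in near-linear time.

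By induction, a cut of weight less than $k/4$ splits no current node, and so it cannot separate consecutive nodes of an interval. This gives (ii). A node of degree less than $k$ cannot split a $k$-strong set that is still entirely present. This gives (i), again by induction.

Let $\mathcal R_0$ be the partition with one part. For $0\le i<\ell$, obtain $\mathcal R_{i+1}$ by applying Refine to $H[Q]$ for every $Q\in\mathcal R_i$. By (i), every $k$-strong component lies within one part of every $\mathcal R_i$.

(a) Put $\mathcal B=\mathcal R_\ell$. Call an edge *$i$-internal* if its ends lie in one part of $\mathcal R_i$. Call a $(k/16)$-strong component *live at level $i$* if an $i$-internal edge leaves it, and let $p_i$ count these components.

Apply the Fact to the subgraph induced by the live components. The $i$-internal edges between components weigh at most $kp_i/16$. Thus at most $p_i/2$ components have $i$-internal boundary of weight at least $k/4$. By (ii), every other component splits no part of $\mathcal R_{i+1}$, and so is not live at level $i+1$.

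Hence $p_{i+1}\le p_i/2$, and $p_{\ell-1}=0$. By (ii) once more, no $(k/16)$-strong component splits a part of $\mathcal R_\ell$.

(b) For $i<\ell$, let each $Q\in\mathcal R_i$ *select* one largest part of $\mathcal R_{i+1}$ inside it. An unselected part has at most half the size of its parent. Since $2^\ell>n$, every vertex lies in a selected set. Let $\mathcal C$ consist of the maximal selected sets.

If $X$ splits the set selected by $Q$, then by (ii) it cuts weight at least $k/4$ inside $H[Q]$. Each edge lies in at most one graph $H[Q]$ per level, and there are $\ell$ levels. This proves (b). ∎

## 5. A balanced cut or a near-circulation

A circulation crosses every cut equally in both directions, so its arcs can be treated as undirected edges. The next lemma finds either a cheap balanced cut or a large weight of such edges.

**Lemma 6.** *Let $U\subseteq V$, let $\mu:U\to\mathbb R_{\ge0}$ have total $M>0$, and let $K\ge1$. Suppose $U$ is partitioned into $U_1,U_2$, each of $\mu$-measure at least $M/3$. At cost $\tilde O(\operatorname{vol}(U))$, one can find one of the following.*

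*(a) A set $X\subseteq U$ with $\partial_U(X)\le M/K$ and $\mu(X),\ \mu(U\setminus X)\ge M/(48\ell)$.*

*(b) An undirected bipartite graph $J$ between $U_1$ and $U_2$, with $O(\operatorname{vol}(U))$ edges, total weight at least $M/12$, and weighted degree at most $\mu(v)$ at each $v$, such that*
$$\partial_J(X)\le4\ell K\,\partial_U(X)+M/n\qquad\text{for all }X\subseteq U.$$

*Proof.* Every maximum flow in this proof is computed in the subgraph induced by $U$, with fresh capacities $Kw$.

Compute a maximum flow with supplies $\mu$ on $U_1$ and demands $\mu$ on $U_2$. If its value is less than $M/6$, then (1) gives a set $X$ with
$$\mu(U_1\cap X)+\mu(U_2\setminus X)+K\partial_U(X)<M/6.$$
Both $X$ and $U\setminus X$ then have measure at least $M/6$, and we return (a).

Otherwise, replace each path of a flow decomposition by one *marked arc* with the same endpoints and amount. Call the resulting weighted digraph $g$. Its total weight lies between $M/6$ and $M$. The marked weight incident to $v$ is at most $\mu(v)$, and the weight entering any $X$ is at most $K\partial_U(X)$.

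We now turn $g$ into a near-circulation. For the current $g$, let $z(v)$ be the outgoing weight minus the incoming weight at $v$, and let $I=\frac12\sum_v|z(v)|$. Note that $z(U)=0$ and $|z(X)|\le I$ for all $X$.

For $j=0,\dots,\ell-1$, iteration $j$ begins with $I\le2^{-j}M$. It sets $\rho=24\ell\,2^{-j}$ and performs two steps.

**Step 1: spread the imbalance.** Write $g$ as a circulation plus an acyclic part $h$. Make two passes, which only decrease $h$.

- Visit the vertices in a topological order of $h$. If $z(v)>\rho\mu(v)$, decrease $h$ on arcs leaving $v$ until $z(v)=\rho\mu(v)$.
- Visit the vertices in the reverse order. If $z(v)<-\rho\mu(v)$, decrease $h$ on arcs entering $v$ until $z(v)=-\rho\mu(v)$.

These decreases are possible because $h$ has the same imbalances as $g$. Within a pass, $z(v)$ does not change after $v$ is visited. So the first pass establishes $z\le\rho\mu$. The second pass preserves this, because it raises $z(v)$ only to a nonpositive value. Afterwards,
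$$|z(v)|\le\rho\mu(v)\quad\text{for all }v\in U.\tag{2}$$

A decrease by $x$ lowers $|z|$ by $x$ at the visited vertex and raises it by at most $x$ at the other end of the arc. So $I$ never increases.

At the end of a pass, each vertex at which decreases were made has $|z(v)|=\rho\mu(v)$, and these values of $z$ have a common sign. These vertices therefore have total measure at most $I/\rho\le M/(24\ell)$. Only arcs incident to them were decreased. Hence each pass loses at most $M/(24\ell)$ of marked weight.

**Step 2: halve the imbalance.** Compute a maximum flow with supplies $\max(-z,0)$ and demands $\max(z,0)$. Add it to $g$ as unmarked arcs. By (1), the new imbalance is
$$\max_{X\subseteq U}\,[z(X)-K\partial_U(X)],$$
where $z$ is taken before the addition. If this is at most $2^{-j-1}M$, continue.

Otherwise, a maximizing set $X$ has $K\partial_U(X)\le z(X)\le M$ and $z(X)=-z(U\setminus X)>2^{-j-1}M$. By (2), both sides have measure at least $2^{-j-1}M/\rho=M/(48\ell)$. We return (a).

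**Conclusion.** Suppose all iterations finish. Let $J$ consist of the remaining marked arcs, with directions ignored. Its weight is at least $M/6-2\ell\cdot M/(24\ell)=M/12$.

The weight of $g$ entering any $X$ is at most $(\ell+1)K\partial_U(X)$. The weight leaving $X$ exceeds the weight entering it by at most $I\le2^{-\ell}M\le M/n$. Adding the two directions gives (b). ∎

## 6. The skeleton

Fix the parameters
$$Z=96\ell^2,\qquad K=24\ell Z^3,\qquad c=5\ell KZ=O(\ell^{10}),\qquad\kappa=1/1536.$$

**Lemma 7.** *At cost $\tilde O(m)$, one can compute a linear order $\prec$ on $V\cup\{r\}$ with $r$ first, an undirected graph $H$ on $V$ with $\tilde O(m)$ edges, a partition of $V$ into groups, and an arc set $E_P$ for each group $P$, such that:*

- **(S1)** *$\partial_H(X)\le c\,\partial(X)$ for all $X\subseteq V$.*
- **(S2)** *Every group lies within a $\kappa$-strong component of $H$.*
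- **(S3)** *Every arc belongs to at most $Z$ of the sets $E_P$.*
- **(S4)** *For every group $P$ and every $v\in P$, the arcs of $E_P$, with capacities $w$, support a flow of value $1/2$ from $\{u:u\prec v\}$ to $v$.*

*Proof.* The algorithm runs for at most $Z$ rounds. It maintains $H$, a partition into groups satisfying (S2), and a list of ordered partitions $\mathcal Q_1,\mathcal Q_2,\dots$ of $V$. Each round appends at most one ordered partition. Let $F_i$ be the set of *backward arcs* of $\mathcal Q_i$, that is, the arcs from a later part to an earlier part. Arcs leaving $r$ are never backward.

Each group is *active* or *housed*. A housed group $P$ has a *home* $(i,U)$, where $U\in\mathcal Q_i$ and $P\subseteq U$. Different groups have different homes. We maintain this invariant:

> $(*)$ If $(i,U)$ is a home, then for each stored index $j\ge i$, the arcs of $F_j$ with head in $U$ weigh at most $1/(2Z)$.

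Initially $H$ and the list are empty, and each vertex is an active group. We stop when no group is active. Let $N$ be the number of active groups at the start of a round, and define
$$\Phi=\sum_{P\text{ active}}(2+\log_2|P|).$$
Each term is at most $\ell$. We show that each round decreases $\Phi$ by at least $N/96\ge\Phi/(96\ell)$. Initially $\Phi=2n$, and $2n\,e^{-Z/(96\ell)}<2$. So $Z$ rounds suffice.

**Decomposition.** Put $\mu(v)=2^{-\lceil\log_2|P|\rceil}$ if $v$ lies in an active group $P$, and $\mu(v)=0$ otherwise. Each active group has measure in $(1/2,1]$, so $N/2<\mu(V)\le N$.

Process sets $U$ recursively, starting with $V$. If one active group holds more than $2/3$ of $\mu(U)$, declare $U$ *pure* and stop.

Otherwise, divide $U$ into two sides, each of measure at least $\mu(U)/3$, without splitting any set $P\cap U$. For one side, take a single such set if it has measure at least $\mu(U)/3$; if there is none, add sets greedily until that threshold is reached. Apply Lemma 6.

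- In outcome (a), recurse on $X$ and $U\setminus X$, placing $X$ first.
- In outcome (b), declare $U$ *mixed*, keep the graph returned, and stop.

The result is an ordered partition $\mathcal Q$ into pure and mixed parts. Every set in the recursion has positive measure, and hence measure between $2^{-\ell}$ and $2^\ell$. A child has at most $1-1/(48\ell)$ times the measure of its parent. So there are at most $Z$ levels, and the cost is $\tilde O(m)$.

The cuts made at one level weigh at most $N/K$ in total. Thus the backward arcs $F$ of $\mathcal Q$ satisfy
$$w(F)\le ZN/K.\tag{3}$$

**Case 1: the mixed parts have total measure at least $N/4$.** We discard $\mathcal Q$ and merge groups. Let $J$ be the union of the graphs kept for the mixed parts, and add $J$ to $H$. The parts are disjoint, so for nonempty $X\subseteq V$,
$$\partial_J(X)\le4\ell K\,\partial(X)+N/n\le5\ell K\,\partial(X).\tag{4}$$

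Every edge of $J$ joins two different active groups. Contracting the active groups gives a loopless graph $\bar J$ on $N$ nodes, with weighted degrees at most $1$ and total weight at least $N/48$.

Put $k=1/96=16\kappa$. By the Fact, weight at least $N/96$ lies inside the $k$-strong components of $\bar J$. So at least $N/48$ nodes lie in non-singleton components, and there are at most $N-N/96$ components.

Compute the partition $\mathcal B$ of Lemma 5 for $\bar J$ and $k$, and merge the groups in each part. This performs at least $N/96$ pairwise merges. Merging groups of sizes $a$ and $b$ decreases $\Phi$ by $2+\log_2\frac{ab}{a+b}\ge1$.

We check that (S2) is preserved. Consider a $\kappa$-strong component of $\bar J$. Let $Y$ be the union of the old $\kappa$-strong components of $H$ that contain its groups. A cut of $Y$ that splits one of these old components has weight at least $\kappa$. Any other cut of $Y$ induces a cut of the chosen component of $\bar J$, so it also has weight at least $\kappa$. Thus $Y$ is $\kappa$-strong in the new $H$. By Lemma 5(a), every merged group lies in such a set $Y$.

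**Case 2: otherwise.** The pure parts have total measure at least $N/4$. Append $\mathcal Q$ to the list, say as $\mathcal Q_i$. For each pure part $U$ with majority group $P$, remove $P\cap U$ from $P$ and make it a new group with home $(i,U)$. This preserves (S2) and houses measure at least $N/6$.

An active group that loses measure $x$ loses at least an $x$ fraction of its vertices. Its term in $\Phi$ either disappears or decreases by at least $-\log_2(1-x)$. In both cases it decreases by at least $x$. So $\Phi$ decreases by at least $N/6$.

Next restore $(*)$. For each housed group, old or new, check whether the arcs of $F$ with head in its home weigh more than $1/(2Z)$. If so, the group loses its home and becomes active.

Each vertex lies in at most $Z$ homes, one per stored partition. By (3), the number of reactivated groups is at most
$$2Z^2w(F)\le2Z^3N/K=N/(12\ell).$$
They add at most $N/12$ to $\Phi$. The net decrease is at least $N/12$.

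**The output.** At termination every group is housed. Summing (4) over the rounds gives (S1), and (S2) was maintained throughout.

Let $\mathcal Q_1,\dots,\mathcal Q_q$ be the final list, and let $\pi_j(v)$ be the position of the part of $\mathcal Q_j$ containing $v$. Order $V$ lexicographically by
$$(\pi_q(v),\pi_{q-1}(v),\dots,\pi_1(v)),$$
breaking ties arbitrarily, and put $r$ first.

For a group $P$ with home $(i,U)$, let $E_P$ consist of the arcs with head in $U$ that are not in $F_i\cup\dots\cup F_q$. Each vertex lies in at most $Z$ homes, which gives (S3).

Let $v\in P$. By $(*)$, every $X$ with $v\in X\subseteq U$ is entered by arcs of $E_P$ of weight at least $1-Z\cdot\frac1{2Z}=\frac12$. So $E_P$ supports a flow of value $1/2$ from outside $U$ to $v$.

Consider a path of this flow that starts at $u\ne r$. It has no backward arc of $\mathcal Q_j$ for any $j\ge i$, so $\pi_j(u)\le\pi_j(v)$ for all $j\ge i$. The inequality is strict for $j=i$, since $u\notin U$. Hence $u\prec v$, which proves (S4). ∎

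## 7. Proof of Theorem 3

Compute the skeleton. Apply Lemma 5 to $H$ with $k=\kappa$, and call the parts of $\mathcal C$ *classes*. By (S2), every group lies within one class.

Put $D=d(V)$. We maintain a nonnegative mass vector $x$ on $V\cup\{r\}$ of total $D$, initially equal to $d$. A change of $x$ has *congestion $a$* if it decreases $x(X)$ by at most $a\,\partial(X)$ for every $X\subseteq V$. Congestions of successive changes add.

It suffices to reach, with total congestion $\beta$, a vector supported on $A\cup\{r\}$ with $|A|\le4D$. Indeed, every $X\subseteq V\setminus A$ then ends with no mass, so $d(X)\le\beta\,\partial(X)$.

To *pull mass back* along a flow means to subtract from each sink the amount it receives and add to each source the amount it sends. This decreases $x(X)$ by the net flow into $X$, which is at most the flow on arcs entering $X$.

### Stage 1: concentrate the mass in few classes

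The *leader* of a class is its first vertex under $\prec$. Process the classes in decreasing order of their leaders. For a class $C$ with leader $v$, do the following.

- If $x(C)>1/2$, call $C$ *heavy* and leave its mass in place.
- Otherwise, gather all its mass at $v$. Let $P$ be the group containing $v$. By (S4), there is a flow of value $x(v)$ in $E_P$ from $\{u:u\prec v\}$ to $v$. Compute one, and pull the mass back along it.

Pulled mass goes to $r$ or to a class with an earlier leader, which has not yet been processed. So at the end, all mass outside $r$ lies in heavy classes, and each of them still holds more than $1/2$. The set $R$ of their leaders has $|R|\le2D$.

A gathering step changes $x(X)$ only if $X$ splits the class, and then by at most $1/2$. By Lemma 5(b) and (S1), all gathering steps together have congestion $2\ell c/\kappa$.

Different classes use different groups. By (S3), all the flows together have congestion $Z$ and cost $\tilde O(m)$.

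### Stage 2: concentrate the mass on few vertices

Let $T=\{v\in V\setminus R:x(v)>0\}$. This set will only shrink, so each of its vertices always shares a class with a vertex of $R$. Put $\gamma=\kappa/(16\ell)$. While $|T|>2D$, perform the following step.

Let $L=\{t\in T:x(t)\le1\}$, so that $|L|\ge|T|/2$. Give the vertices of $L$ distinct nonzero $\ell$-bit labels. Let $L_j$ be the set of those whose $j$-th bit is $1$.

For each $j$, compute a maximum flow with capacities $cw$, unit demands on $L_j$, and unlimited supplies on $\{r\}\cup R\cup(L\setminus L_j)$. By (1), its value is
$$\phi_j=c\,\partial(X_j)+|L_j\setminus X_j|$$
for some $X_j\subseteq V$ disjoint from $R\cup(L\setminus L_j)$.

**Claim.** $\sum_j\phi_j\ge\kappa|L|/8$.

*Proof.* Call $t\in L$ *good* if $t\in X_j$ whenever $t\in L_j$. Every other vertex of $L$ contributes at least $1$ to $\sum_j|L_j\setminus X_j|$.

Partition $V$ into cells according to membership in $X_1,\dots,X_\ell$. The membership pattern of a good vertex is its label. The pattern of every vertex of $R$ is zero. So the good vertices lie in distinct cells, none of which meets $R$.

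Each of these cells splits a class, so by Lemma 5(b) its boundary in $H$ weighs at least $\kappa/4$. An edge between cells lies on the boundary of two cells and is cut by some $X_j$. By (S1),
$$\frac\kappa4\cdot\#\{\text{good vertices}\}\le2\sum_j\partial_H(X_j)\le2\sum_jc\,\partial(X_j).$$
Adding the two contributions proves the claim. ∎

Choose $j$ with $\phi_j\ge2\gamma|L|$. Let $B\subseteq L_j$ be the set of sinks that receive at least $\gamma$ in this flow. The other sinks receive at most $\gamma|L|$ in total, and each sink receives at most $1$. So $|B|\ge\gamma|L|$.

Keep only the flow paths ending in $B$, and rescale each by a factor of at most $1/\gamma$. This shows that the demands $x(t)\le1$, for $t\in B$, can all be met from the same sources with capacities $cw/\gamma$. Find such a flow with one more maximum-flow call, and pull the mass back along it.

This step has congestion $c/\gamma$. It removes $B$ from $T$ and adds no vertex to $T$. So $|T|$ shrinks by a factor of $1-\gamma/2$ or better, and the loop ends after $O(\ell/\gamma)=O(\ell^2)$ steps, each of cost $\tilde O(m)$.

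Return $A=R\cup T$, which has size at most $4D$. The total congestion is
$$\beta=2\ell c/\kappa+Z+O(\ell^2)\cdot c/\gamma=O(\ell^{13}).$$
This proves Theorem 3. ∎

## 8. Size of the numbers

Suppose the input weights are integers at most $W$, and use an oracle that returns integral flows for integral capacities. A phase of Lemma 4 has $\tau=2^j\tau_0/\Delta$, with $2^j\le m\Delta$.

After rescaling, all weights are integer multiples of $\eta=1/(2^{j+2\ell}\tau_0)$. So are the demands $d(v)$, the measures $\mu(v)$ and the thresholds $\rho\mu(v)$. The capacity multipliers $K$, $c$ and $1/\gamma$ are integers.

Maximum flows, flow decompositions, the passes in Lemma 6, and the movements of mass all preserve integrality in units of $\eta$. The path rescaling in Stage 2 is used only to prove feasibility and is never carried out. Infinite capacities can be replaced by one more than the sum of the finite ones.

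Thus every flow instance has integer capacities at most $W\cdot\mathrm{poly}(m)$ in units of $\eta$. This completes the proof of Theorem 1 and justifies the running times stated after Theorems 1 and 2.
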